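\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title[Typical trajectories on homothety surfaces]{Staircases, holonomy, and typical\\ trajectories on homothety surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on every closed homothety surface, almost every direction is either Morse--Smale or minimal. Unless the surface is a translation surface, almost every direction is Morse--Smale as soon as the genus is at most $2$, or some singular point has nontrivial holonomy, or there is a horizon saddle connection. This proves a conjecture of Ghazouani for these surfaces. In the remaining cases we reduce the conjecture to the assertion that every non-translation surface has a hyperbolic closed trajectory. As an application, if $f$ is any piecewise-linear circle homeomorphism other than a rotation, then $f+t$ has rational rotation number for almost every $t$.
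\end{abstract}

\maketitle

When the sides of polygons are glued by homotheties, a straight line on the resulting surface may be dense, may spiral toward a closed loop, or may accumulate on a lamination with Cantor cross-section. Bowman and Sanderson \cite{BS} determined which behavior occurs in each direction for a family $X_s$ of genus-$2$ surfaces. Their main theorem says that attracting and repelling loops govern an open set of directions of full measure, whose complement has Hausdorff dimension $0$. Their proof rests on explicit formulas for the return maps.

Ghazouani conjectured that the full-measure statement holds on every homothety surface that is not a translation surface. Here we prove that laminations are negligible on all homothety surfaces. We then prove the conjecture for all surfaces of genus $1$ or $2$, and for all surfaces of any genus that have nontrivial holonomy around a singular point. Earlier work is discussed in \S\ref{SS:remarks}, together with the case that we leave open.

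Definitions, results, and a few classical tools are in \S\ref{S:definitions}. The next three sections are technical: \S\ref{S:wandering} treats wandering intervals, \S\ref{S:staircase} studies how saddle connections approximate a typical minimal direction, and \S\ref{S:energy} attaches a subharmonic function to the holonomy. The main theorems are deduced in \S\ref{S:proofs} and applied to maps of the circle in \S\ref{S:related}.

\section{Definitions and results}\label{S:definitions}

\subsection{Homothety surfaces}

\begin{defn}
A \emph{homothety surface} is a closed, connected, oriented surface $X$ obtained from finitely many plane triangles by gluing their sides in pairs with maps $z\mapsto az+b$, $a>0$. The set $Z$ of vertices is the \emph{singular set}.
\end{defn}

These are also called dilation surfaces. We allow $Z$ to contain regular points, called \emph{marked points}. After marking finitely many points, every closed dilation surface in the sense of \cite{BGT} has this form.

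Continuing a chart $z$ along a loop $\gamma$ replaces it by $e^{\rho(\gamma)}z+b$. This defines the \emph{holonomy class} $\rho\in H^1(X\setminus Z;\R)$, and $X$ is a \emph{translation surface} when $\rho=0$. A point $p\in Z$ has a cone angle $2\pi k_p$ and a \emph{multiplier} $e^{2\pi r_p}$, where $2\pi r_p$ is the value of $\rho$ on a small positive loop around $p$. Note that $\sum_p r_p=0$.

An open convex plane set is \emph{free} if it comes with a map to $X\setminus Z$ that is a homothety in local charts. This map need not be injective.

\subsection{Trajectories and directions}

A \emph{trajectory} is a line of constant slope $m\in\mathbb{RP}^1$, stopped if it meets $Z$. When $m\ne\infty$, \emph{forward} means that $x$ increases. A \emph{separatrix} is a trajectory that leaves $Z$, forward or backward, and a \emph{saddle connection} has both ends in $Z$. A closed trajectory is a \emph{cycle}. It is \emph{hyperbolic} if $\rho$ is nonzero on it, in which case it is attracting or repelling. Any other cycle lies in a flat cylinder bounded by saddle connections. Only countably many directions contain a saddle connection.

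\begin{defn}
A direction without saddle connections is \emph{Morse--Smale} if it has finitely many cycles and every infinite half-trajectory converges to one of them. It is \emph{minimal} if every infinite half-trajectory is dense in $X$. Otherwise it is \emph{exceptional}. We write $\cU$, $\cM$, and $\cC$ for these three sets of directions.
\end{defn}

A direction without saddle connections in which the closure of some trajectory is a lamination with Cantor cross-section belongs to $\cC$. Marking points changes each of the three sets by a countable set.

A set $A\subset\R$ is \emph{porous} if for every $m\in A$ there are $c>0$ and arbitrarily small $r$ such that $(m-r,m+r)\setminus A$ contains an interval of length $cr$. A countable union of porous sets is \emph{$\sigma$-porous}. Such a set has measure $0$ by the Lebesgue density theorem.

\subsection{Main results}

The first theorem has no hypothesis on the surface. Wandering intervals are defined in \S\ref{S:wandering}.

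\begin{thm}\label{T:main1}
Let $X$ be any homothety surface.
\begin{enumerate}
\item The set $\cU$ is open.
\item The set $\cC$ is $\sigma$-porous. In particular, almost every direction is Morse--Smale or minimal.
\item The directions having a wandering interval whose $n$th iterate has length $O(n^{-A})$ for every $A$ form a set of Hausdorff dimension $0$.
\end{enumerate}
\end{thm}

Following \cite{Tahar}, a saddle connection is a \emph{horizon} if there is a uniform bound on the number of times a trajectory can cross it.

\begin{thm}\label{T:main2}
Let $X$ be a homothety surface that is not a translation surface. The Morse--Smale directions form an open set of full measure in each of the following cases:
\begin{enumerate}
\item $X$ has genus at most $2$;
\item some singular point has multiplier different from $1$;
\item $X$ has a horizon saddle connection.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:main3}
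Suppose that $X$ is not a translation surface and that $\cU$ does not have full measure. Then some limit of affine images of $X$ is a homothety surface of the same genus that is not a translation surface and has no hyperbolic cycle in any direction.
\end{thm}

\subsection{Remarks on results}\label{SS:remarks}

Ghazouani's conjecture \cite{Gh} (see also \cite[\S2]{HW}) was known for the surfaces $X_s$ \cite{BS}, for the disco surface \cite{BFG}, and, in a version with boundary, for one-holed tori \cite{BG,HW}. Ghazouani proved that the vertical direction is Morse--Smale on almost every torus with two singular points \cite{Gh}. In case (iii) of Theorem~\ref{T:main2}, Tahar showed that an open dense set of directions is Morse--Smale \cite{Tahar}.

For general surfaces, cycles exist in a dense set of directions \cite{BGT}. That every non-translation surface has even one \emph{hyperbolic} cycle is a conjecture from \cite{DFG}, restated in \cite{BGT,Tahar}. Theorem~\ref{T:main3} shows that, genus by genus, this conjecture is equivalent to Ghazouani's. We do not settle either one for surfaces of genus at least $3$ that have no horizon and whose multipliers all equal $1$.

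Theorem~\ref{T:main1} contains the measure and dimension statements about directions in \cite[Theorem~1.1]{BS}. Indeed, the edge joining the two halves of $X_s$ is a horizon, so $\cM$ is empty. A wandering interval eventually stays in one half, where it shrinks by the factor $s$ at each return, so part (iii) applies to all of $\cC$ by Lemma~\ref{L:trichotomy}. A related dimension bound for piecewise contractions is due to Gaiv\~ao \cite{Ga}. Part (ii) may be contrasted with \cite{MMY}, where wandering intervals are found in affine models of almost every interval exchange of genus at least $2$.

Several of our arguments adapt known ideas. Lemma~\ref{L:trichotomy} is a form of the standard structure theory (cf.\ \cite{Liousse,Sch,Tahar}). The porosity argument and Lemma~\ref{L:tails} are modeled on a lemma of Cassels \cite{Cassels}, and simple arcs are counted as in \cite{BiSe}. Staircases of empty rectangles appear in \cite{Gu}. Theorem~\ref{T:balance}(ii) is an analogue of the recurrence theorem of Kerckhoff, Masur, and Smillie \cite{KMS}. Subharmonicity of the Hodge norm, and of energy in general, is due to Forni \cite{Forni} and Toledo \cite{Toledo}, and our use of boundary values is in the spirit of Kotani \cite{Kotani}. The idea of playing hyperbolic cycles against a density point of minimal directions comes from \cite{Gh}.

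\subsection{Boundary values}

We use three classical facts, for which see \cite{GM}. A holomorphic self-map of the upper half-plane $\HH$ has finite nontangential limits almost everywhere (Fatou). A holomorphic function with nontangential limit $0$ on a set of positive measure vanishes identically (Privalov). On a rectifiable Jordan curve, harmonic measure and length have the same null sets (F.\ and M.\ Riesz). The usual proof of the second fact also gives the following.

\begin{lemma}\label{L:privalov}
Let $W:\HH\to\R$ be continuous and subharmonic. The set of $m\in\R$ such that $W(\zeta)\to-\infty$ as $\zeta\to m$ with $|\Re\zeta-m|\le\Im\zeta$ has measure $0$.
\end{lemma}

\begin{proof}
Otherwise, by Egorov's theorem, the convergence is uniform on a compact set $F$ of positive measure. The Jordan domain $\{\operatorname{dist}(\Re\zeta,F)<\Im\zeta<1+\operatorname{diam}F\}$ has rectifiable boundary. On it $W$ is bounded above and tends to $-\infty$ at $F$, which has positive harmonic measure. This forces $W\equiv-\infty$ there.
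\end{proof}

\subsection{Delaunay triangulations}\label{SS:delaunay}

By a theorem of Veech (see \cite[Appendix]{DFG} and \cite[\S3.1]{BGT}), every homothety surface as defined above has a straight triangulation with vertex set $Z$ in which each triangle is inscribed in a free round disk.

\section{Wandering intervals}\label{S:wandering}

Fix a direction $m$ without saddle connections, and let $\Gamma$ be the union of the open edges of the triangulation. Following trajectories forward to the next edge gives an injective piecewise-affine map $f$ of $\Gamma$. Both $f$ and $f^{-1}$ are defined off a finite set. An open interval in $\Gamma$ is \emph{clean} if its closure lies in $\Gamma$ and $f^{\pm1}$ are defined on that closure. In any family of disjoint intervals, all but finitely many are clean.

\begin{defn}
A \emph{homterval} is a maximal open interval on which all forward iterates of $f$ are defined. An interval $G$ is \emph{forward wandering} if the sets $f^n(G)$, $n\ge0$, are distinct clean homtervals. \emph{Backward wandering} intervals are defined using $f^{-1}$.
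\end{defn}

\begin{lemma}\label{L:trichotomy}
Every exceptional direction has a forward or backward wandering interval.
\end{lemma}

\begin{proof}
Suppose that there is none. We first show that the iterates of any homterval $G$ shrink to an attracting cycle. Let $G_n$ be the homterval containing $f^n(G)$. If the $G_n$ were distinct, they would be clean for large $n$. Maximality would then give $G_n=f^{-1}(G_{n+1})$, and $G_n$ would be wandering. So $f^k(G_n)\subset G_n$ for some $n$ and $k\ge1$. There is no flat cylinder, so this affine map is a strict contraction. Its fixed point in $\overline{G_n}$ lies on a closed path of slope $m$. This path avoids $Z$ because there is no saddle connection, so it is a cycle. The same reasoning applies to $f^{-1}$.

Now suppose that some infinite half-trajectory does not converge to a cycle, and let $\Omega$ be its set of accumulation points in $\Gamma$. This set is closed and invariant. It is nonempty, because trajectories that accumulate at a vertex also accumulate on a separatrix. It meets no cycle, because all cycles are hyperbolic. Call the components of $\Gamma\setminus\Omega$ gaps.

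The maps $f^{\pm1}$ send clean gaps onto gaps. Since $f$ is injective and only finitely many gaps are not clean, only finitely many gaps reach a non-clean gap in both time directions. If there were infinitely many gaps, one of them would therefore have all its forward, or all its backward, iterates clean. These iterates would shrink to a cycle. This is impossible, since their endpoints lie in $\Omega$.

Hence the boundary of $\Omega$ in $\Gamma$ is a finite invariant set. Each of its points would lie on a cycle or a saddle connection, so it is empty. Thus $\Omega$ is a union of edges. If it contains one side of a triangle, it contains all three, and so $\Omega=\Gamma$. In particular there are no cycles. The same argument now applies to every infinite half-trajectory, and $m\in\cM$.

In the remaining case every infinite half-trajectory converges to a cycle. Each point of $\Gamma$ then lies in the open basin, forward or backward, of some cycle, and this basin meets no other cycle. Infinitely many cycles would accumulate at a point of $\Gamma$. So there are finitely many, and $m\in\cU$.
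\end{proof}

For $q\in\Gamma$, fix a chart centered at $q$. Let $V_q$ be the set of developed endpoints $(x,y)$, with $x>0$, of straight segments from $q$ to $Z$. It does not depend on $m$. The next lemma says that a direction with a wandering interval is badly approximable by $V_q$.

\begin{lemma}\label{L:bad}
Let $G$ be a forward wandering interval for $m\ne\infty$, and let $q\in G$. There are $\eta,c,C>0$ with the following properties.
\begin{enumerate}
\item Every $(x,y)\in V_q$ satisfies $|y-mx|\ge\eta$.
\item For infinitely many $n$, some segment from $q$ to $Z$ that crosses $n$ edges satisfies $|y-mx|\le C$ and $x\ge c/|f^n(G)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trajectories from $G$ develop onto a strip of constant width. The triangle that they enter through $f^n(G)$ therefore develops to a size comparable with $1/|f^n(G)|$. This tends to infinity, because the intervals $f^n(G)$ are disjoint.

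Let $H_n\supset\overline G$ be the maximal open interval on which $f^n$ is defined. The interior of $\bigcap H_n$ is $G$, so $H_{n+1}\ne H_n$ for infinitely many $n$. For such $n$, a trajectory from $H_n$ crosses $n$ edges and then runs from a side of a triangle to the opposite vertex $v$. The trajectories from $H_n$, followed until they leave this triangle, sweep out a free convex region. The segment from $q$ to $v$ lies in this region, so $|y-mx|$ is bounded at $v$. For large $n$, the coordinate $x$ of $v$ is at least a constant times the size of the last triangle. This proves (ii).

It follows that the free strip over $G$ is infinitely long. Together with a small disk around $q$, it contains $\{x>0,\ |y-mx|<\eta\}$ for some $\eta>0$. This proves (i).
\end{proof}

\section{Staircases of saddle connections}\label{S:staircase}

We turn to minimal directions. The goal of this section is Theorem~\ref{T:balance}, which limits how badly $X$ degenerates when it is compressed along a typical minimal direction. Here and in \S\ref{S:energy}, the letters $C$ and $c$ denote positive constants that depend only on $X$.

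\subsection{Normalization}\label{SS:normal}

\begin{lemma}\label{L:extend}
One can mark finitely many points so that the following holds. The map defining a free parallelogram with angles at least $\pi/4$ extends continuously to the closure, and it extends as an immersion across every boundary point that is not sent to $Z$.
\end{lemma}

\begin{proof}
Let $K$ be the complement of small open neighborhoods of the vertices. A trajectory that crosses infinitely many edges keeps returning to $K$. For each $q\in K$ choose a small round disk $B_q$ centered at $q$ in a chart, with sizes bounded below on the compact set $K$. Mark a finite set that meets every concentric disk $\frac14B_q$.

A boundary point $b$ of the parallelogram is the apex of a cone of angle $\pi/4$ that lies inside the parallelogram near $b$. Suppose that the axis of this cone crosses infinitely many edges as it approaches $b$. Choose $z$ on the axis, close to $b$, with image $q\in K$. The developed copy of $B_q$ at $z$ has radius at most $|z-b|$, since otherwise the trajectory would continue through $b$. As $\sin(\pi/8)>1/4$, the copy of $\frac14B_q$ lies in the parallelogram. It contains a marked point, which is a contradiction. So the axis has a limit in $X$, and a chart or cone neighborhood at this limit gives the extension.
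\end{proof}

We say that $X$ is \emph{normalized} if these points have been marked and there is no vertical saddle connection. The latter can be arranged by an arbitrarily small rotation. For the rest of this section $X$ is normalized and $E=\cM\cap[-1,1]$.

\subsection{Quadrants and corners}

For $m\in E$ we use the coordinates $x$ and $h=y-mx$, and ``horizontal'' and ``rectangle'' refer to their axes. No saddle connection is horizontal or vertical. The \emph{width} and \emph{height} of a segment are its increments in $x$ and $h$, taken in absolute value.

The vertical rays at $p\in Z$ cut a neighborhood of $p$ into $2k_p$ \emph{sectors}. On each sector we fix a chart centered at $p$ and independent of $m$. The charts on adjacent sectors differ by fixed factors. The horizontal rays cut each sector into two \emph{quadrants}. Let $d$ be the total number of quadrants on $X$. A quadrant $Q$ has a neighbor $Q^{\rm h}$ across its horizontal ray and a neighbor $Q^{\rm v}$ across its vertical ray.

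\begin{defn}
A \emph{corner} of $Q$ is a saddle connection that starts in $Q$ and is the diagonal of a free rectangle.
\end{defn}

The corners of $Q$ form a staircase: as their widths increase, their heights decrease. Let $L_Q(\eta)$ be the supremum of the widths of free rectangles of height $\eta$ that lie in $Q$ with a vertex at $p$. Fix a small $\eta_0=2^{-n_0}$ such that $L_Q(2\eta_0)\ge100\eta_0$ for all $Q$ and all $m\in E$. Since $m$ is minimal, $L_Q(\eta)$ is finite. For $\eta\le2\eta_0$, Lemma~\ref{L:extend} shows that $L_Q(\eta)$ is the least width of a saddle connection in $Q$ of height less than $\eta$, and that this least width is attained by a corner. For the sector $Q\cup Q^{\rm h}$ we write $L=\min(L_Q,L_{Q^{\rm h}})$.

Set $|(x,h)|_t=\max(2^{-t}|x|,|h|)$. A \emph{$t$-square} is a ball for this norm. Let $R_Q(t)$ be the greatest height of a free $t$-square in $Q$ with a vertex at $p$. Then $R_Q(t)$ is nonincreasing and tends to $0$. We always take $t$ so large that every $R_Q(t)$ is much smaller than $\eta_0$. In that range $R_Q(t)=\inf|\sigma|_t$, where $\sigma$ runs over the corners of $Q$. Define
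\[
s_p(t)=-\log_2\min_{Q\text{ at }p}R_Q(t),
\qquad
\Xi(t)=\max_{p\in Z}\ \log_2\frac{\max_{Q\text{ at }p}R_Q(t)}{\min_{Q\text{ at }p}R_Q(t)}.
\]
Each $s_p$ is positive, nondecreasing, $1$-Lipschitz, and tends to infinity.

\begin{thm}\label{T:balance}
For almost every $m\in E$, the following hold as $t\to\infty$:
\begin{enumerate}
\item $\Xi(t)=O(\log s_p(t))$ for every $p\in Z$;
\item $\liminf\Xi(t)<\infty$.
\end{enumerate}
\end{thm}

\subsection{Two geometric lemmas}

\begin{lemma}\label{L:two}
Let $(x,h)$ and $(x',h')$, with $x<x'$, be two corners of $Q$ that end in the same quadrant. Then, in the chart of $Q$,
\[
L_{Q^{\rm v}}(h)<hx'/h'
\qquad\text{and}\qquad
L_{Q^{\rm h}}(hx'/x)<x'.
\]
\end{lemma}

\begin{proof}
By symmetry we may take $Q$ to be an upper right quadrant. Develop the first rectangle as $(0,x)\times(0,h)$. Develop the second from the common endpoint $(x,h)$. Its lower left vertex is then the singular point $v=(x-\lambda x',\,h-\lambda h')$ for some $\lambda>0$. Neither closed rectangle contains the lower left vertex of the other, and the second is flatter. Hence $x/x'<\lambda<h/h'$.

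Seen from the origin, $v$ lies in $Q^{\rm v}$, at height less than $h$ and at width less than $\lambda x'<hx'/h'$. A free rectangle in $Q^{\rm v}$ cannot contain $v$, because its map to $X$ agrees with that of the second rectangle on their overlap. This gives the first inequality.

Likewise, seen from $v$, the origin lies in $Q^{\rm h}$, at height less than $h$ and at width less than $\lambda x'$. To return to the chart of $Q$ we divide by $\lambda>x/x'$. This gives the second inequality.
\end{proof}

By Lemma~\ref{L:extend}, every $q\in X\setminus Z$ is the center of a maximal free $t$-square, and this square has a singular point on its boundary. Let $\delta(q)$ be half its height. In each chart $\delta$ is locally $1$-Lipschitz for $|\cdot|_t$, and under changes of chart it scales like a length. Let $N_p(\lambda)$ be the neighborhood of $p$ given in the sector charts by $|\cdot|_t<\lambda2^{-s_p(t)}$.

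\begin{lemma}\label{L:squares}
There is $\lambda_0\in(0,\frac12)$, depending only on $X$, such that the following hold.
\begin{enumerate}
\item A free $t$-square with $p$ on its boundary has height at most $C2^{\Xi(t)-s_p(t)}$ in the charts at $p$.
\item The sets $N_p(\lambda_0)$ are embedded and disjoint, and on them $\delta=|\cdot|_t$.
\item For $\lambda\le\lambda_0$, the integral of $\delta^{-2}\,2^{-t}dx\,dh$ over $X\setminus\bigcup_pN_p(\lambda)$ is at most $C(\Xi(t)+\log(1/\lambda))$.
\item If $\emptyset\ne Z_1\subsetneq Z$, then some corner inscribed in a free $t$-square joins $Z_1$ to $Z\setminus Z_1$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item The square contains a $t$-square of half its height with a vertex at $p$.
\item Take a point of $N_p(\lambda_0)$ and the $t$-square centered there that has $p$ on its boundary. For small $\lambda_0$ it lies well inside the union of the free $t$-squares of the quadrants at $p$. So it is the maximal square, and its boundary has only one singular point. Thus the point of $X$ determines both $p$ and the segment joining it to $p$.
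\item Every $q$ is the endpoint of a segment of norm $\delta(q)$ that starts at some $p$. By (i), it suffices to integrate $|\cdot|_t^{-2}$ over $\lambda2^{-s_p}\le|\cdot|_t\le C2^{\Xi-s_p}$ in each sector.
\item The points whose maximal square touches $Z_1$ form a nonempty closed subset of $X\setminus Z$. So do those whose maximal square touches $Z\setminus Z_1$. These two sets cover a connected space, so some square touches both. The two boundary points span a free rectangle.\qedhere
\end{enumerate}
\end{proof}

\subsection{Typical staircases}

For $n\ge n_0$ and $m\in E$, let $D_n(m)$ be the least integer $D\ge1$ such that, with $\eta=2^{-n}$, every quadrant $Q$ and its sector satisfy:
\begin{enumerate}[label=(\alph*)]
\item $L(\eta)<L(2^{-D}\eta)$;
\item $L_Q(\eta)\le2L(2^{-D}\eta)$;
\item the widths of the corners of $Q$ with height in $[\eta,2\eta)$ lie in at most $D$ of the intervals $[2^i,2^{i+1})$.
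\end{enumerate}
Each condition persists when $D$ increases. If no such $D$ exists, put $D_n=\infty$.

\begin{lemma}\label{L:tails}
The set $\{m\in E:D_n(m)>D\}$ has measure at most $Ce^{-cD}$.
\end{lemma}

\begin{proof}
By symmetry, let $Q$ be an upper right quadrant. For a saddle connection $\sigma$ in its sector, write $x_\sigma$ for its width and $m_\sigma$ for its slope in the coordinates $(x,y)$. Its height is $|m_\sigma-m|x_\sigma$. All the saddle connections below have $x_\sigma\ge100\eta$.

Let $\kappa=2^{-D}\le1/4$. If (a) fails at $m$, then some $\sigma$ has $x_\sigma=L(\eta)$ and $|m-m_\sigma|<\kappa\eta/x_\sigma$. Consider all the $\sigma$ that arise in this way. We claim that the intervals of radius $\eta/(4x_\sigma)$ around their slopes are disjoint. Suppose that those of $\sigma$ and $\sigma'$ meet, with $x_{\sigma'}\le x_\sigma$. At a slope $m$ that produced $\sigma$, the height of $\sigma'$ is less than $\eta$. Hence $x_{\sigma'}=x_\sigma$, and both end on the same vertical side of a free rectangle. This forces $\sigma=\sigma'$. It follows that $\sum\eta/x_\sigma\le C$, so (a) fails on a set of measure at most $C\kappa$.

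For (b) and (c), let $0<\kappa\le2$ and $\ell_i=2^{-i}\eta$. Let $A_i$ be the set of $m\in E$ such that $L_Q(\eta)\ge2^{i+1}$ and some $\sigma$ in the sector has width in $[2^i,2^{i+1})$ and height less than $\kappa\eta$. Call such a $\sigma$ a witness. For slopes just below $m_\sigma$, it lies in $Q$ and has height less than $\eta$. More precisely,
\begin{equation}\label{Eq:hole}
(m_\sigma-\ell_i/2,\ m_\sigma)\cap A_{j}=\emptyset\qquad\text{for all }j\ge i.
\end{equation}

Let $\mathcal J_i$ consist of the half-open dyadic intervals of length $\ell_i/2$ that meet $A_i$, and let $\mathcal J=\bigcup\mathcal J_i$. For $J\in\mathcal J_i$, choose a witness for a point of $J\cap A_i$, and let $J^*$ be the middle third of the interval in \eqref{Eq:hole}. A point of $J^*$ is within $3\ell_i$ of $J\cap A_i$, and at distance at least $\ell_i/6$ from every $A_j$ with $j\ge i$. A given point therefore lies in such intervals $J^*$ for at most five values of $i$, and in boundedly many for each $i$. Since $|J^*|=|J|/3$, we obtain
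\begin{equation}\label{Eq:carleson}
\sum_{J\in\mathcal J,\ J\subset I}|J|\le C|I|\qquad\text{for every interval }I.
\end{equation}

If (b) fails, then $m\in\bigcup A_i$ with $\kappa=2^{-D}$. Suppose that $m<m'$ both lie in $J\cap A_i$, where $J\in\mathcal J_i$, and let $\sigma$ be a witness for $m'$. Then $m_\sigma<m'$, because $L_Q(\eta)>x_\sigma$ at $m'$. By \eqref{Eq:hole}, $m_\sigma\le m$, and so $m'-m<\kappa\ell_i$. Thus $|J\cap A_i|\le2\kappa|J|$. By \eqref{Eq:carleson}, (b) fails on a set of measure at most $C2^{-D}$.

Finally take $\kappa=2$. A corner of height at least $\eta$ has width at most $L_Q(\eta)$. So if (c) fails, then $m$ lies in at least $D$ of the sets $A_i$, and hence in at least $D$ members of $\mathcal J$. By \eqref{Eq:carleson}, at most half of any dyadic interval $I$ is covered more than $2C$ times by the members of $\mathcal J$ inside $I$. Iterating this bound gives the estimate $Ce^{-cD}$.
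\end{proof}

\subsection{Comparing quadrants}

In what follows $M\ge M_0$ is an integer, where $M_0$ is a large constant depending only on $X$. Fix $m\in E$. A time $t$ is \emph{$M$-good} if $D_n\le M$ whenever $n\ge n_0$ and $|n-s_p(t)|\le M^2$ for some $p$.

\begin{lemma}\label{L:compare}
Let $t$ be $M$-good.
\begin{enumerate}
\item If $n\ge n_0$ and $|n-s_p(t)|\le M^2/2$, then every quadrant $Q$ at $p$ has a corner with height in $[2^{-n-(d+2)M},2^{-n})$.
\item $\Xi(t)\le CM$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item Put $\eta=2^{-n}$ and $\eta_j=2^{-jM}\eta$ for $j\ge1$. Suppose that the corner of width $L_Q(\eta)$ has height less than $\eta_{d+2}$. By (a) and (b),
\[
L_Q(\eta)/2\le L(\eta_1)<\dots<L(\eta_{d+1})<L(\eta_{d+2})\le L_Q(\eta).
\]
The corners that realize $L(\eta_1),\dots,L(\eta_{d+1})$ must then belong to $Q^{\rm h}$. Two of them, $(x,h)$ and $(x',h')$ with $x<x'$, end in the same quadrant. We have $hx'/x<2\eta_1\le\eta$. Lemma~\ref{L:two} now gives $L_Q(\eta)<x'$, which contradicts the displayed inequalities.

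\item Let $N=(d+1)(d+2)$. We start from a quadrant $Q$ at $p$ with the smallest $R_Q$ and go around $p$. At each step we show that the next quadrant $Q'$ satisfies $R_{Q'}\le2^{NM+1}R_Q$ in the chart of $Q$. There are at most $d$ steps, so all the indices $n$ that we use stay within $M^2/2$ of $s_p(t)$.

Let $\eta$ be the power of $2$ with $2^{NM}R_Q<\eta\le2^{NM+1}R_Q$, and suppose that $R_{Q'}>\eta$. If $Q'=Q^{\rm h}$, then (b) gives
\[
L_Q(2^{-M}\eta)\ge L_{Q'}(\eta)/2\ge2^{t-1}\eta.
\]
So $R_Q\ge2^{-M}\eta$, which is false.

If $Q'=Q^{\rm v}$, then by (i) the quadrant $Q$ has $d+1$ corners with heights in $(R_Q,\eta)$. Their rectangles are free, so each of them satisfies $2^{-t}x\le R_Q<h$. Two of them end in the same quadrant, and Lemma~\ref{L:two} gives $L_{Q'}(h)<hx'/h'<2^th$. This contradicts $h<R_{Q'}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Comparing singular points}

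Let $S=\sum_ps_p$ and $B=3|Z|+2$. For an interval $J$ of times, write $S(J)$ for the increase of $S$ on $J$.

\begin{lemma}\label{L:clocks}
If every time in a compact interval $I$ is $M$-good and $S(I)=M^B$, then every $s_p$ increases by at least $1$ on $I$.
\end{lemma}

\begin{proof}
The \emph{time} of a corner $\sigma=(x,h)$ of $Q$ is $t_\sigma=\log_2(x/h)$. Note that $R_Q(t_\sigma)=h$. Say that $p$ is \emph{idle} on $J\subset I$ if no corner at $p$ has its time in the interior of $J$. We make two observations.

First, if $p$ is idle on $J$, then $s_p$ increases by at most $CM$ on $J$. Indeed, by Lemma~\ref{L:compare} each $Q$ at $p$ has a corner whose height is smaller than $R_Q(\min J)$ by a factor of at most $2^{CM}$. Its time exceeds $\min J$, so it is at least $\max J$.

Second, suppose that $s_p$ increases by $O(M)$ on $J$ and that $S(J)\ge M^3$. Then $p$ is idle on some $J'\subset J$ with $S(J')\ge2S(J)/M^3$. Indeed, by Lemma~\ref{L:compare}(ii), the corners at $p$ with times in $J$ have heights in $O(M)$ dyadic ranges. By (c), their times are covered by $O(M^2)$ intervals of length $2$. Since $S$ is Lipschitz, one of the complementary intervals will do.

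Now suppose that some $s_p$ increases by less than $1$ on $I$. We show by induction that, for $1\le j\le|Z|$, there is a set $Z_1$ of $j$ points, all idle on an interval $J$ with $S(J)\ge M^{B-3j}$. The case $j=1$ is the second observation.

Given $Z_1\ne Z$ and $J$, choose $u$ that cuts $J$ into an earlier part $J^-$ and a later part $J^+$ with $S(J^-)=S(J^+)$. By Lemma~\ref{L:squares}, there is a corner $\sigma$ from some $p\in Z_1$ to some $p'\notin Z_1$ such that, in the chart at $p$,
\begin{equation}\label{Eq:edge}
|\sigma|_u\le2^{CM-s_p(u)},\qquad |\sigma|_{t}\ge2^{-s_p(t)}\quad\text{for all }t.
\end{equation}
The same inequalities hold at $p'$. Since $p$ is idle, $t_\sigma$ is not interior to $J$.

If $t_\sigma\ge\max J$, then $|\sigma|_t=2^{u-t}|\sigma|_u$ on $J$. By \eqref{Eq:edge} and the first observation, $J^+$ has length $O(M)$. This contradicts $S(J^+)\ge M^5/2$. So $t_\sigma\le\min J$, and $|\sigma|_t$ is constant on $J$. By \eqref{Eq:edge} at $p'$, the function $s_{p'}$ increases by at most $CM$ on $J^-$. The second observation, applied to $p'$ and $J^-$, completes the inductive step.

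For $j=|Z|$ we obtain $S(J)\ge M^2$, whereas the first observation gives $S(J)\le CM$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:balance}]
For $n\ge0$, let $M_n$ be the least integer $M\ge M_0$ such that
\[
D_{n'}\le\max\big(M,\ |n-n'|^{1/(B+1)}\big)\qquad\text{for all }n'\ge n_0.
\]
By Lemma~\ref{L:tails}, $|\{M_n>M\}|\le Ce^{-cM}$ uniformly in $n$. By the Borel--Cantelli lemma, for almost every $m$ the $M_n$ are finite and $M_n=O(\log n)$. Fix such an $m$ and set $M(t)=\max_pM_{\lfloor s_p(t)\rfloor}$. Then $M(t)=O(\log S(t))$.

Starting from a large $t_0$, choose times $t_j$ with $S(t_{j+1})=S(t_j)+M(t_j)^B$. All times in $[t_j,t_{j+1}]$ are $M(t_j)$-good. Lemma~\ref{L:clocks} gives
\begin{equation}\label{Eq:advance}
s_p(t_{j+1})\ge s_p(t_j)+1\qquad\text{for all $p$ and $j$.}
\end{equation}
On the other hand, the recursion gives $S(t_j)=O(j^2)$. So $S=O(s_p^2)$ for every $p$. Since $\Xi(t)\le CM(t)$ by Lemma~\ref{L:compare}, part (i) follows.

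If (ii) fails, then $M(t_j)\to\infty$. Each $M(t_j)$ equals $M_n$ for some $n\le S(t_j)$ of the form $\lfloor s_p(t_j)\rfloor$. By \eqref{Eq:advance}, each $n$ is used for at most $|Z|$ values of $j$. Moreover, the sum of $M(t_j)^B$ over all $j$ with $S(t_j)\le N$ is at least $N-S(t_0)$. For every $M$ we therefore have
\[
\liminf_{N\to\infty}\ \frac1N\sum_{n\le N}M_n^B\,\mathbf 1_{\{M_n>M\}}\ge\frac1{|Z|}.
\]
By Fatou's lemma, the set of such $m$ has measure at most $|Z|\sup_n\int_{\{M_n>M\}}M_n^B\,dm$. This tends to $0$ as $M\to\infty$.
\end{proof}

\section{The energy of the holonomy}\label{S:energy}

For $\zeta\in\HH$, the local coordinates $z=y-\zeta x$ make $X$ a Riemann surface $X_\zeta$. At $p\in Z$ we take $z$ from a fixed chart centered at $p$, with $\log z$ real on a fixed upward ray. One turn around $p$ adds $2\pi(r_p+ik_p)$ to $\log z$, so
\[
w_p=\exp\big((\log z)/(k_p-ir_p)\big)
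\]
is a holomorphic coordinate at $p$. The charts $(\zeta,z)$ and $(\zeta,w_p)$ make $\HH\times X$ a holomorphic family of compact Riemann surfaces.

Call a closed, locally bounded real $1$-form $\alpha$ on $X\setminus Z$ \emph{admissible} if $\alpha-r_p\,d\arg w_p$ is bounded near each $p$ in the coordinate $w_p$. Define
\[
\cE(\alpha)=\lim_{\epsilon\to0}\bigg(\int_{X\setminus\bigcup\{|w_p|<\epsilon\}}\alpha\wedge*\alpha+2\pi\sum_pr_p^2\log\epsilon\bigg),
\]
and let $W(\zeta)$ be the infimum of $\cE$ over admissible forms in the class $\rho$. When all $r_p$ vanish, $\rho\in H^1(X;\R)$ and $W(\zeta)=\|\rho\|_\zeta^2$ is the square of its Hodge norm on $X_\zeta$.

\begin{thm}\label{T:energy}
The function $W$ has the following properties.
\begin{enumerate}
\item It is finite, continuous, and subharmonic on $\HH$.
\item If all $r_p$ vanish and $\rho\ne0$, then $\liminf_{\epsilon\to0}W(m+i\epsilon)>0$ for almost every $m\in\R$.
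\item Suppose that $X$ is normalized, $m\in E$, $t$ is large, and $|\Re\zeta-m|\le\Im\zeta=2^{-t}$. Then
\[
W(\zeta)\le C\big(1+\Xi(t)\big)-c\sum_pr_p^2\,s_p(t).
\]
\end{enumerate}
\end{thm}

\begin{proof}\hfill
\begin{enumerate}
\item Choose a canonical system of curves $A_j,B_j$ that avoid $Z$, and set $a_j=\rho(A_j)$ and $b_j=\rho(B_j)$. Let $\omega_j$ be the normalized holomorphic forms on $X_\zeta$, and let $\Pi$ be the period matrix. Let $\psi$ be the meromorphic form with $A$-periods $a_j$ whose only poles are at most simple, with residue $-ir_p$ at each $p\in Z$. Put $v_j=\int_{B_j}\psi-b_j$. All of these depend holomorphically on $\zeta$.

Let $\xi=(\Im\Pi)^{-1}\Re v$ and $\gamma=\Re(i\sum\xi_j\omega_j)$. The harmonic form $\Re\psi+\gamma$ is admissible and has the periods of $\rho$. Any other admissible form in this class differs from it by $d\phi$ with $\phi$ Lipschitz. Since $*\Re\psi=\Im\psi=-r_p\,d\log|w_p|+O(1)$, Stokes' theorem shows that $d\phi$ is orthogonal to it. Hence $W=\cE(\Re\psi+\gamma)$.

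Let $\beta_j$ be a fixed closed form supported near $A_j$, such that $\int\alpha\wedge\beta_j=\int_{A_j}\alpha$ for closed $\alpha$. The form $\Im\psi$ has no $A$-periods and no periods around $Z$, so
\[
\Im\psi=\sum_j(\Im v_j)\beta_j+dG,\qquad G=-r_p\log|w_p|+g_p+O(|w_p|)\ \text{ near }p.
\]
The $A$-periods of $\gamma$ vanish, so $\int\gamma\wedge\Im\psi=0$. Applying Stokes' theorem to $\Re\psi\wedge dG$, we find
\begin{equation}\label{Eq:W}
W=a\cdot\Im v+2\pi\sum_pr_pg_p+(\Re v)^T(\Im\Pi)^{-1}(\Re v).
\end{equation}
Up to a fixed linear combination of the $\Im v_j$, the difference $g_p-g_{p'}$ is the imaginary part of the integral of $\psi$ from $p'$ to $p$, regularized in the coordinates $w_{p'}$ and $w_p$. It is therefore harmonic in $\zeta$. Since $\sum r_p=0$, the first two terms of \eqref{Eq:W} are harmonic. The last term is the maximum, over real vectors $\xi$, of the harmonic functions $2\xi\cdot\Re v-\xi^T(\Im\Pi)\xi$. So it is subharmonic.

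\item Now $v=\Pi a-b$, and \eqref{Eq:W} becomes
\[
W=\bar v^T(\Im\Pi)^{-1}v\ge|v|^2/\operatorname{tr}\Im\Pi.
\]
For real $\xi\ne0$ the function $\xi^T\Pi\xi$ maps $\HH$ to itself. So $\Pi$ has finite nontangential limits almost everywhere. Because $(a,b)\ne0$, the vector $v$ is not identically zero. By Privalov's theorem its limit is nonzero almost everywhere.

\item We build a test form from the function $\delta$ of Lemma~\ref{L:squares}. Since $\delta$ scales like a length, $d\log\delta$ is a closed form in the class $\rho$. The linear map $(2^{-t}x,h)\mapsto z$ is bi-Lipschitz with absolute constants. So the energy density of $d\log\delta$ is at most $C\delta^{-2}2^{-t}dx\,dh$.

With $0\le\arg z\le2\pi k_p$, we have $(k_p^2+r_p^2)\log|w_p|=k_p\log|z|-r_p\arg z$. We can thus choose $\varrho_p>0$ with
\[
\log_2\varrho_p=-\frac{k_p}{k_p^2+r_p^2}\,s_p(t)+O(1)
\]
such that $\{|w_p|\le2\varrho_p\}\subset N_p(\lambda_0)$ and $\{|w_p|\le\varrho_p\}\supset N_p(c)$. On the larger disk,
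\[
d\log\delta=r_p\,d\arg w_p+d\phi,\qquad \phi=\log\frac{|\cdot|_t}{|z|}+k_p\log\frac{|w_p|}{\varrho_p}.
\]
The function $\phi$ is single-valued. On the annulus $\varrho_p\le|w_p|\le2\varrho_p$ it is bounded and has bounded energy. Multiply it by a standard cutoff that vanishes for $|w_p|\le\varrho_p$ and equals $1$ for $|w_p|\ge2\varrho_p$. This turns $d\log\delta$ into an admissible form $\alpha$ in the class $\rho$. By Lemma~\ref{L:squares}(iii),
\[
\cE(\alpha)\le C\big(1+\Xi(t)\big)+2\pi\sum_pr_p^2\log\varrho_p.\qedhere
\]
\end{enumerate}
\end{proof}

\section{Classifying trajectories}\label{S:proofs}

\subsection{Attracting cycles}

We begin with Theorem~\ref{T:main1}(i). If $m\in\cU$, then each of the finitely many separatrices converges to a hyperbolic cycle. This property persists for nearby directions, which therefore have no saddle connection and are not minimal.

Suppose that such a direction had a wandering interval $G$. By maximality, an endpoint of $G$ is an accumulation point of crossings of separatrices. So it lies on a cycle. Then some iterate of $G$ overlaps $G$, which is impossible. By Lemma~\ref{L:trichotomy}, the nearby directions are in $\cU$.

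\subsection{Laminations}

We next prove parts (ii) and (iii) of Theorem~\ref{T:main1}. By Lemma~\ref{L:trichotomy} and symmetry, it is enough to treat finite slopes with a forward wandering interval. Let $q$ range over a countable dense subset of $\Gamma$, and $\eta$ over the positive rationals. Let $\cC_{q,\eta}$ be the set of slopes for which $q$ lies in such an interval and Lemma~\ref{L:bad}(i) holds with this $\eta$.

For each $(x,y)\in V_q$, the open interval of radius $\eta/x$ around $y/x$ misses $\cC_{q,\eta}$. By Lemma~\ref{L:bad}(ii), every $m\in\cC_{q,\eta}$ is within $C/x$ of such a center for arbitrarily large $x$, where $C$ depends on $m$. So $\cC_{q,\eta}$ is porous, and (ii) follows.

A segment from $q$ to $Z$ is a simple arc. Its sequence of edges, and hence its developed endpoint, is determined by the following data: the number of its pieces that cut off each vertex of each triangle, the side from which it leaves $q$, the position of $q$ among its crossings of that edge, and the angle of the triangulation in which it ends. So the number of segments that cross $n$ edges is $O(n^{A_0})$, where $A_0$ depends only on $X$.

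Let $m$ be a slope as in (iii), and let $A>0$. By Lemma~\ref{L:bad}(ii), for infinitely many $n$ it lies within $n^{-A}$ of the slope of one of these segments. The set of such $m$ has Hausdorff dimension at most $(A_0+1)/A$. Letting $A\to\infty$ proves (iii).

A dense trajectory crosses every saddle connection that is not parallel to it infinitely often. So a surface with a horizon has $\cM=\emptyset$, and Theorem~\ref{T:main2}(iii) follows.

\subsection{Nontrivial multipliers}\label{SS:multipliers}

Suppose that $\cU$ does not have full measure. By Theorem~\ref{T:main1}, $\cM$ has positive measure. After rotating and marking points, we may assume that $X$ is normalized and that $E$ has positive measure.

Assume that $r_p\ne0$ for some $p$. For almost every $m\in E$, Theorems \ref{T:balance}(i) and \ref{T:energy}(iii) give
\[
W(\zeta)\le O(\log s_p(t))-c\,r_p^2\,s_p(t)\longrightarrow-\infty
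\]
as $\zeta\to m$ with $|\Re\zeta-m|\le\Im\zeta=2^{-t}$. This contradicts Lemma~\ref{L:privalov}, and so Theorem~\ref{T:main2}(ii) is proved.

\subsection{Limit surfaces}

To prove Theorem~\ref{T:main3}, we normalize $X$ as in \S\ref{SS:multipliers}. We now know that all $r_p$ vanish. Choose a density point $m$ of $E$ at which Theorems \ref{T:balance}(ii) and \ref{T:energy}(ii) hold. Choose $t_n\to\infty$ with $\Xi(t_n)$ bounded. Let $X_n$ be the affine image of $X$ with coordinates $(2^{-t_n}x,h)$, on which $t_n$-squares are true squares. Constants in this subsection may depend on $m$, but not on $n$. We first find triangulations of the $X_n$ that do not degenerate.

We claim that for small $\theta>0$, the square of half-side $\theta\delta(q)$ around any $q$ is embedded. Suppose that two of its points $z_1\ne z_2$ have the same image. Then a homothety $H$ of ratio $1+O(\theta)$ carries $z_1$ and its maximal square to $z_2$ and its maximal square. Let $v$ be a singular point on the boundary of the first square. Then $H(v)$ is a singular point on the boundary of the second, and both are within $O(\theta)\delta(q)$ of a point common to the two squares. Since $\Xi(t_n)$ is bounded, parts (i) and (ii) of Lemma~\ref{L:squares} force $H(v)=v$. But then a separatrix from $v$ passes twice through the same point, which is impossible.

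Fix $\lambda$ much smaller than $\lambda_0$, and let $X'=X_n\setminus\bigcup N_p(\lambda)$. Mark a maximal subset of $X'$ whose squares of half-side $\theta\delta/10$ are disjoint. By Lemma~\ref{L:squares}(iii) it has boundedly many points. A saddle connection that leaves a new point $q'$ has length at least $\theta\delta(q')/10$.

Consider a Delaunay triangle for the enlarged singular set (\S\ref{SS:delaunay}), inscribed in a free disk with center $q$ and radius $\varrho$. If $q\in X'$, then maximality gives $\varrho\le\theta\delta(q)$. The vertices are then new points at which $\delta$ is comparable with $\delta(q)$. If $q\in N_p(\lambda)$, then $\varrho=O(\lambda2^{-s_p})$. Each side then has an endpoint that is a new point of $N_p(\lambda_0)\setminus N_p(\lambda)$. In both cases every side has length at least $c\varrho$.

So $X_n$ is made of boundedly many triangles with angles bounded below. Along a subsequence, the gluing pattern is constant and each triangle converges up to scale. The limits glue to a homothety surface $Y$ of the same genus.

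The piecewise-affine maps $Y\to X_n$ are uniformly quasiconformal, and the holonomy classes of the $X_n$ pull back to classes that converge to that of $Y$. If $Y$ were a translation surface, we would have $W(m+i2^{-t_n})\to0$. This is contrary to the choice of $m$.

Finally, a hyperbolic cycle survives small changes of the triangles and of the direction. If $Y$ had one, there would be an interval $J$ of finite slopes, each of which has a cycle on $X_n$ for all large $n$. Then $m+2^{-t_n}J$ would miss $E$, although $m$ is a density point. This proves Theorem~\ref{T:main3}.

\subsection{Genus at most two}

By Theorem~\ref{T:main3}, we obtain Theorem~\ref{T:main2}(i) if we rule out a surface $Y$ of genus $g\le2$ that has $\rho\ne0$ and no hyperbolic cycle. On such a surface $\cU$ is empty. So almost every direction is minimal, and all $r_p$ vanish by \S\ref{SS:multipliers}. Thus $\rho$ is a nonzero class in $H^1(Y;\R)$. We write the cup product with a dot.

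Let $m\in\cM$ be finite. Averaging along an infinite orbit of $f$ gives a finite invariant transverse measure. By minimality it has no atoms and has full support. Locally it is $dF$, where $F$ is a continuous, strictly increasing function of $h=y-mx$. Let $\mu_m\in H^1(Y;\R)$ be its class. For $m<m'$, the two local primitives form positively oriented charts of a translation structure on $Y$. Its area is the cup product, so
\begin{equation}\label{Eq:positive}
\mu_m\cdot\mu_{m'}>0.
\end{equation}

We claim that
\begin{equation}\label{Eq:small}
\|\mu_m\|_{m+i\epsilon}\to0\qquad\text{as }\epsilon\to0.
\end{equation}
Cover $Y$ by finitely many charts and cone neighborhoods, with primitives $F_j$ and a partition of unity $\chi_j$. Let $F_j^\epsilon$ be the linear interpolation of $F_j$ at the levels $h\in\epsilon\Z$. Near a singular point we do this separately between consecutive separatrices, on which $h=0$. The form
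\[
dF+d\sum_j\chi_j(F_j^\epsilon-F_j)=\sum_j\chi_j\,dF_j^\epsilon+\sum_j(F_j^\epsilon-F_j)\,d\chi_j
\]
represents $\mu_m$. The energy of $P\,dx+Q\,dh$ at $\zeta=m+i\epsilon$ is $\int(P^2/\epsilon+\epsilon Q^2)\,dx\,dh$. Hence each term on the right has energy $O(\sum_l\Delta_l^2)$, where the $\Delta_l$ are the increments of $F_j$ between consecutive levels. Their sum is bounded and their maximum tends to $0$. This proves \eqref{Eq:small}.

Now $|\mu_m\cdot\rho|\le\|\mu_m\|_\zeta\|\rho\|_\zeta$. Apply Theorems \ref{T:balance}(ii) and \ref{T:energy}(iii), together with \eqref{Eq:small}, to finitely many normalized rotations of $Y$. We conclude that $\mu_m\cdot\rho=0$ for almost every $m$. If $g=1$, these $\mu_m$ are multiples of $\rho$, which contradicts \eqref{Eq:positive}.

Let $g=2$. Complete $\rho$ to a basis $\alpha,\beta,\rho$ of $\rho^\perp$ with $\alpha\cdot\beta=1$. The holomorphic forms $\omega$ on $Y_\zeta$ with $[\omega]\cdot\rho=0$ form a line that varies holomorphically. Since $i\int\omega\wedge\bar\omega>0$, this line has a generator $\omega_\zeta$ with
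\[
[\omega_\zeta]\equiv\alpha+\varphi(\zeta)\beta\pmod\rho,\qquad \tfrac i2\int\omega_\zeta\wedge\bar\omega_\zeta=\Im\varphi(\zeta).
\]
Thus $\varphi$ is a holomorphic self-map of $\HH$. For almost every $m$ we can write $\mu_m\equiv a_m\alpha+b_m\beta$ modulo $\rho$. By \eqref{Eq:positive}, the points $b_m/a_m\in\mathbb{RP}^1$ are well defined and pairwise distinct. Moreover,
\[
|a_m\varphi(\zeta)-b_m|^2=|\mu_m\cdot[\omega_\zeta]|^2\le2\|\mu_m\|_\zeta^2\,\Im\varphi(\zeta).
\]
By \eqref{Eq:small}, $\varphi(m+i\epsilon)\to b_m/a_m$. So $\varphi$ is an inner function whose boundary map is injective on a set of full measure.

Such a function is a M\"obius map. To see this, pass to the unit disk and arrange that $\varphi(0)=0$. The boundary map then preserves Lebesgue measure and is almost everywhere injective. So the powers $\varphi^n$, $n\in\Z$, form an orthonormal basis of $L^2$ of the circle. The identity function is orthogonal to all of them except $\varphi$, and hence is a multiple of $\varphi$.

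After changing $\alpha,\beta$ by an element of $\mathrm{SL}(2,\R)$, we may therefore assume that $\varphi(\zeta)=\zeta$. In charts write $\omega_\zeta=u_\zeta\,(dy-\zeta\,dx)$. We compute the integrals of $\omega_\zeta\wedge\omega_{\zeta'}$, $\omega_\zeta\wedge\bar\omega_{\zeta'}$, and $\omega_\zeta\wedge\bar\omega_\zeta$ as cup products. For $\zeta\ne\zeta'$ this gives
\[
\int u_\zeta u_{\zeta'}\,dx\,dy=\int u_\zeta\bar u_{\zeta'}\,dx\,dy=\int|u_\zeta|^2\,dx\,dy=1.
\]
By the equality case of the Cauchy--Schwarz inequality, $u_\zeta=u_{\zeta'}=\bar u_{\zeta'}$. So $u_\zeta$ is real and holomorphic, and hence is a nonzero constant in each chart. Rescaling each chart by $|u_\zeta|$ turns all transition maps into translations. This contradicts $\rho\ne0$ and completes the proof of Theorem~\ref{T:main2}.

\section{Related maps}\label{S:related}

Let $f$ be a bijection of $\R/\Z$ that is affine and increasing on each of $n$ arcs, and suppose that not all of its slopes equal $1$. Take the cylinder $[0,1]\times\R/\Z$ and glue $(1,y)$ to $(0,f(y))$. The result is a homothety surface that is not a translation surface. Trajectories of slope $t$ induce the map $f+t$ on the circle $\{1\}\times\R/\Z$. We call this map Morse--Smale or minimal when the direction $t$ is.

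The Euler characteristic of the surface is $|Z|-n$, so its genus is at most $2$ when $n\le4$. A \emph{break point} of $f$ is a point where $f$ is continuous and has two different one-sided slopes. It gives a singular point whose multiplier is the ratio of these slopes. Theorems \ref{T:main1} and \ref{T:main2} now yield the following.

\begin{cor}
For almost every $t$, the map $f+t$ is Morse--Smale or minimal. If $n\le4$, or if $f$ has a break point, then $f+t$ is Morse--Smale for an open set of $t$ of full measure. In particular, if $f$ is an orientation-preserving piecewise-linear circle homeomorphism other than a rotation, then $f+t$ has rational rotation number for almost every $t$.
\end{cor}

The last statement was proved in \cite{Gh} for almost every $f$ with two break points. For $C^3$ diffeomorphisms it is false: by a theorem of Herman \cite{Herman}, the rotation number of $f+t$ is then irrational on a set of positive measure.

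\end{document}
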